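\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\Hhat}{\hat H}

\begin{document}

\title{The Exact Phase Transition of Fantope Sparse Principal Component Analysis for Multiview Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the semidefinite (Fantope) relaxation of sparse principal component analysis, including its multiview version with elementwise and blockwise penalties. The dimension is proportional to the sample size $n$ and the sparsity is of order $\sqrt n$. Existing theory locates the limit of the relaxation only up to constant factors, and we find it exactly. On pure noise, the optimal value converges to a constant given by a finite-dimensional variational formula. Under a spiked covariance model with loadings of equal magnitude, this constant determines a threshold above which the solution is consistent and below which its overlap with the signal vanishes. For the elementwise penalty, the same threshold decides whether the solution has rank one and recovers the support exactly. The proof reduces the program to a convex problem in a Hilbert space that is Gaussian under entrywise operations and free under spectral operations.
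\end{abstract}

\section{Introduction}

In a multiview study, several groups of features are recorded on each subject, and a source of variation may involve all of the groups, some of them, or only one. Matrix decompositions such as JIVE \cite{lock} and SLIDE \cite{slide} separate these kinds of variation, and rates of estimation are now available for the joint part \cite{song}. Xiao and Xiao \cite{xiao} approach the problem through sparse principal component analysis (PCA). Their estimator, SIPCA, maximizes explained variance over the Fantope with one penalty on entries and another on blocks. With one feature per view it is the semidefinite relaxation of d'Aspremont et al.\ \cite{dasp}, in the penalized form of Vu et al.\ \cite{vu}.

A basic question about these programs is how weak or how dense a signal they can recover. For $s$ nonzero loadings in dimension $p$, the guarantees in \cite{vu,lei,xiao} require $s\sqrt{\log p/n}$ to be small. Amini and Wainwright \cite{amini} proved support recovery under a weaker condition, on the premise that the solution has rank one. Krauthgamer, Nadler and Vilenchik \cite{knv} showed that, for $p\asymp n$, the relaxation fails once $s$ exceeds a large multiple of $\sqrt n$. Covariance thresholding succeeds below a small multiple of $\sqrt n$ \cite{dm}, and so does the relaxation \cite{dorsi}. Reductions from planted clique indicate that no efficient method improves on the exponent $1/2$ \cite{br,bb}. Recent work has concentrated on faster algorithms \cite{kumar,iak}.

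The critical regime is therefore $s\asymp\sqrt n$. In this regime, Feldman, Misiakiewicz and Romanov \cite{fmr} found exact thresholds for methods that apply a function to each entry of the sample covariance and then take an eigenvector. To our knowledge, no exact result is available for the semidefinite program. The difficulty is present even without a signal. One must minimize the largest eigenvalue of a random matrix over all bounded perturbations of its entries, and the best perturbation depends on the whole matrix.

We solve this problem. Our main result, Theorem \ref{thm:null}, gives the limiting value on pure noise for a class of penalties that includes that of SIPCA. The constant is beyond the reach of the usual analysis: for large penalties, it is one quarter of the bound certified by soft thresholding. Theorem \ref{thm:spike} shows that under a sparse signal the value is the larger of this constant and the value of the noiseless program. Theorem \ref{thm:flat} derives the exact recovery threshold, and Theorem \ref{thm:rank} determines when the solution has rank one.

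The proof uses several existing ideas. We work with graph matrices and their moment bounds \cite{amp}. Expansions in graphs also underlie traffic probability \cite{male}, the analysis of iterative algorithms in \cite{jp}, and constructions for ellipsoid fitting \cite{hkpx}. A single entrywise transformation of a Wishart matrix is known to produce a free semicircular component \cite{cs,fm}. Our passage to the operator norm adapts a net argument of \cite{dm}, and our two comparison inequalities play the role of Gordon's inequality in \cite{toh}. For other random semidefinite programs, see the predictions in \cite{jmr}, the Gaussian equivalence in \cite{bm}, and the improvement on entrywise certificates in \cite{fg}. The new step here is to close a space of matrices under entrywise and spectral operations simultaneously, and then to solve the program in that space by duality.

Section \ref{sec:model} describes the model, the estimator and the limiting constant. Section \ref{sec:theory} states the results, and Section \ref{sec:disc} discusses their scope. All proofs are in the Appendix.

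\subsection{Notation}
We write $\la A,B\ra=\tr(AB^\top)$. The Euclidean or Frobenius norm is $\|\cdot\|_2$ and the operator norm is $\|\cdot\|_{op}$. The sum and the maximum of the absolute entries are $\|\cdot\|_{1,1}$ and $\|\cdot\|_{\infty,\infty}$. A symmetric matrix has the spectral decomposition $A=A_+-A_-$ into positive and negative parts. For a set $T$ of coordinates, $A_{TT}$ is $A$ with all entries outside $T\times T$ set to zero. An event holds with high probability if its probability tends to one. Constants $C$ do not depend on $n$ and may change from line to line.

\section{Sparse spiked covariance model for multiview data}\label{sec:model}

There are $I$ views with $m$ features each, so that $p=Im$. We write $A^{k\ell}$ for the $(k,\ell)$th $m\times m$ block of a $p\times p$ matrix. Each view is scaled to have unit noise variance. We observe $n$ independent vectors from $N(0,\Id+\Theta)$, where $\Theta\succeq0$ is the signal covariance. The data matrix is thus $x(\Id+\Theta)^{1/2}$, with $x$ an $n\times p$ standard Gaussian matrix. Let $S$ be the sample covariance minus $\Id$, and let $S_0=x^\top x/n-\Id$ be its value when $\Theta=0$.

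\subsection{Model estimation}
Let $\omega$ be a norm on $\R^{m\times m}$ and put $\Omega(H)=\sum_{k,\ell}\omega(H^{k\ell})$. For a symmetric matrix $A$, define
\begin{equation}\label{eq:primal}
V(A)=\max_{H\succeq0,\ \tr H=1}\big\{\la A,H\ra-n^{-1/2}\Omega(H)\big\}.
\end{equation}
The estimator $\Hhat$ is any maximizer for $A=S$. The SIPCA program for the leading component, with tuning parameters $\lambda=\tau/\sqrt n$ and $\beta\in[0,1]$, corresponds to
\begin{equation}\label{eq:sipca}
\omega(B)=\tau\big\{\beta\|B\|_{1,1}+(1-\beta)m\|B\|_2\big\}.
\end{equation}
Let $\cB$ be the unit ball of the norm dual to $\omega$. By the minimax theorem,
\begin{equation}\label{eq:dual}
V(A)=\min\big\{\lambda_{\max}(A-U):\ U=U^\top,\ U^{k\ell}\in n^{-1/2}\cB\text{ for all }k,\ell\big\}.
\end{equation}
The following assumption is in force throughout.

\begin{assumption}\label{as:1}
The view size $m$ and the norm $\omega$ are fixed, and $p/n\to\gamma\in(0,\infty)$. The norm $\omega$ is invariant under transposition and under signed permutations of rows and of columns.
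\end{assumption}

\subsection{The limiting constant}
The constant combines a function of the penalty with a function of the spectrum. Let $G$ be an $m\times m$ standard Gaussian matrix and let $\Pi$ be the Euclidean projection onto $\cB$. For $t\ge0$, set
\[
\rho(t)=m^{-2}\,\E\la G,\Pi(tG)\ra,\qquad
\chi(t)=\big\{m^{-2}\,\E\|\Pi(tG)\|_2^2-\rho(t)^2\big\}^{1/2}.
\]

Let $\mathsf w$ follow the Marchenko--Pastur law with ratio $\gamma$, standardized to mean zero and variance one. Let $\mathsf s$ be a standard semicircular variable that is free from $\mathsf w$. Denote the law of $c_1\mathsf w+c_2\mathsf s$ by $\mu_{c_1,c_2}$. Its $R$-transform is $c_1^2z/(1-\sqrt\gamma c_1z)+c_2^2z$, so its Stieltjes transform solves a cubic equation. For $c=(c_0,c_1,c_2)\in\R^3$, put
\[
F(c)=\frac12\int(c_0+u)_+^2\,\mu_{c_1,c_2}(du),\qquad
F_j=\frac{\partial F}{\partial c_j},\qquad
q=\big(2F-F_0^2-F_2^2\big)^{1/2}.
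\]
We define
\begin{equation}\label{eq:Lambda}
\Lambda=\sup_{c:\,F_0(c)>0}\ \inf_{t\ge0}\ 
\frac{F_1(c)-\rho(t)\,q(c)+\chi(t)\,|F_2(c)|}{F_0(c)}.
\end{equation}
The ratio is invariant under positive scaling of $c$, so \eqref{eq:Lambda} is an optimization over three real parameters. For the penalty \eqref{eq:sipca} with a given $\beta$, we write $\Lambda_\tau$.

\section{Theoretical properties}\label{sec:theory}

We first analyze the program on pure noise and then add a signal.

\subsection{Results for pure noise}\label{sec:null}

Consider sequences $M=(M_n)$ of $p\times p$ matrices that are functions of $x$, with
\[
\|M\|_*^2=\limsup_n\,p^{-1}\E\|M_n\|_2^2<\infty.
\]
We identify sequences at distance zero. A diagonal argument shows that the resulting space is complete. Put $W=\sqrt{n/p}\,S_0$, so that $\|W\|_*=1$.

A Lipschitz function $\psi:\R\to\R$ acts on a symmetric matrix through its eigenvalues. Call $f:\R^{m\times m}\to\R^{m\times m}$ \emph{admissible} if it is Lipschitz and commutes with transposition and with signed permutations of rows and columns. Then $f[M]$ denotes the matrix with off-diagonal blocks $p^{-1/2}f(\sqrt pM^{k\ell})$ and zero diagonal blocks. Both operations are Lipschitz in the Frobenius norm.

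\begin{prop}[Entrywise and spectral structure]\label{prop:H}
There is a Hilbert space $\cH$ of symmetric sequences, with inner product $\la M,M'\ra_*=\lim p^{-1}\E\la M_n,M_n'\ra$ and an orthogonal decomposition
\[
\cH=\R\,\Id\oplus\R W\oplus\cS\oplus\cP,\qquad \cP\neq\{0\},
\]
such that the following hold for all admissible $f$ and Lipschitz $\psi$.
\begin{enumerate}[label=(\alph*)]
\item If $M\in\cH$, then $f[M]\in\cH$ and $\psi(M)\in\cH$.
\item Let $M\in\R W\oplus\cS$ have norm one, and put $\rho_f=m^{-2}\E\la f(G),G\ra$. Then $f[M]-\rho_fM\in\cP$ and $\|f[M]\|_*^2=m^{-2}\E\|f(G)\|_2^2$.
\item Let $Y\in\cP$ have norm one, and put $A=c_1W+c_2Y$. Then $\psi(A)\in\operatorname{span}(\Id,W,Y)\oplus\cS$. Moreover, $\la\psi(A),\Id\ra_*=\int\psi\,d\mu_{c_1,c_2}$ and $\|\psi(A)\|_*^2=\int\psi^2\,d\mu_{c_1,c_2}$.
\end{enumerate}
\end{prop}

Thus elements of $\cS$ have Gaussian entries, and nonlinear entrywise operations send them into $\cP$. Elements of $\cP$ have a semicircular spectrum, and nonlinear spectral operations send them into $\cS$.

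Let $\mathcal G$ be the group generated by permutations of the views and signed permutations within views. Call a symmetric sequence $M$ \emph{$L$-regular} if
\[
M(xD)=D^\top M(x)D\ \ (D\in\mathcal G),\qquad
\|M(x)-M(x')\|_2\le Ln^{-1/2}\|x-x'\|_2,
\]
and \emph{regular} if this holds for some fixed $L$.

\begin{prop}[Optimal dual certificate]\label{prop:cert}
For every $\ell>\sqrt\gamma\Lambda$, there are $\epsilon>0$ and a regular sequence $U$ with all blocks in $(1-\epsilon)n^{-1/2}\cB$ such that $\lambda_{\max}(S_0-U)\le\ell$ with high probability.
\end{prop}

\begin{theorem}[Exact value of the relaxation]\label{thm:null}
We have $0<\Lambda\le2+\sqrt\gamma$ and
\[
V(S_0)\longrightarrow\sqrt\gamma\,\Lambda\qquad\text{in probability}.
\]
\end{theorem}

The formula simplifies for a large elementwise penalty.

\begin{corollary}\label{cor:quarter}
Let $m=1$, $\omega(u)=\tau|u|$ and $e_\tau^2=\E(|G|-\tau)_+^2$. Then $\Lambda_\tau=\{1/2+o(1)\}e_\tau$ as $\tau\to\infty$.
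\end{corollary}

The usual certificate in \eqref{eq:dual} clips each entry of $S_0$, which leaves the soft-thresholded matrix. By Proposition \ref{prop:H}, the limiting spectrum of that matrix extends to $\{2+o(1)\}\sqrt\gamma\,e_\tau$. This is four times the true value.

\subsection{Spiked covariance model}\label{sec:spiked}

\begin{assumption}\label{as:2}
The matrix $\Theta$ has bounded rank and bounded operator norm, and $\max_i\Theta_{ii}\to0$. Also $\Theta=\Theta_{TT}$, where $T$ is a union of $O(\sqrt n)$ views.
\end{assumption}

The signal may have several components with arbitrary patterns of sharing among the views in $T$. The number $V(\Theta)$ is deterministic: it is the value of the program without noise.

\begin{theorem}[Phase transition]\label{thm:spike}
Under Assumption \ref{as:2},
\[
V(S)=\max\{V(\Theta),\sqrt\gamma\Lambda\}+o_p(1).
\]
\begin{enumerate}[label=(\roman*)]
\item If $\limsup V(\Theta)<\sqrt\gamma\Lambda$, then $\la\Theta,\Hhat\ra=o_p(1)$.
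\item If $\liminf V(\Theta)>\sqrt\gamma\Lambda$, then $\la\Theta,\Hhat\ra\ge V(\Theta)-o_p(1)$.
\end{enumerate}
\end{theorem}

For a single component with loadings of equal magnitude, the threshold is explicit.

\begin{assumption}\label{as:3}
The penalty is \eqref{eq:sipca} with $\beta$ fixed, and $\Theta=\theta vv^\top$ with $\theta>0$ fixed. The unit vector $v$ has $k$ nonzero entries in each of $g$ views and no others, all of the same magnitude. Here $k$ is fixed and $g/\sqrt n\to\kappa\in(0,\infty)$.
\end{assumption}

Define
\begin{equation}\label{eq:threshold}
\theta_\tau=\tau\kappa\{\beta k+(1-\beta)m\}+\sqrt\gamma\,\Lambda_\tau,
\qquad \theta^*=\inf_{\tau>0}\theta_\tau.
\end{equation}
The first term of $\theta_\tau$ is the penalty paid by the signal. The second is the value that the program can extract from noise.

\begin{theorem}[Exact recovery threshold]\label{thm:flat}
Suppose that Assumption \ref{as:3} holds.
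\begin{enumerate}[label=(\roman*)]
\item If $\theta>\theta_\tau$, then $\|\Hhat-vv^\top\|_2=o_p(1)$.
\item If $\theta<\theta_\tau$, then $v^\top\Hhat v=o_p(1)$.
\item If $\theta<\theta^*$, there is $c>0$ such that, with high probability, $v^\top\Hhat v\le1-c$ simultaneously for all $\tau\ge0$ and all maximizers $\Hhat$.
\end{enumerate}
\end{theorem}

Part (iii) covers every choice of $\lambda$, including choices that depend on the data. Hence $\theta^*$ is the threshold for consistency of the optimally tuned program. Formula \eqref{eq:threshold} also gives an exact criterion for comparing values of $\beta$.

\begin{theorem}[Rank and support recovery]\label{thm:rank}
Suppose that Assumption \ref{as:3} holds with $m=1$. Write $s=g$ for the sparsity, so that $\theta_\tau=\tau\kappa+\sqrt\gamma\Lambda_\tau$.
\begin{enumerate}[label=(\roman*)]
\item If $\theta>\theta_\tau$, then with high probability the maximizer is unique and equals $\hat v\hat v^\top$, where $\hat v$ has the same support and signs as $v$. Moreover, $\|\hat v-v\|_2=O_p(\sqrt{s/n})$.
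\item If $\theta<\theta_\tau$, then with high probability no maximizer has rank one.
\end{enumerate}
\end{theorem}

This settles the rank-one premise of \cite{amini} for the penalized program in the critical regime. The error in part (i) has the order of PCA with known support. For these signals, the bound $s\sqrt{\log p/n}$ of \cite{vu,xiao} does not tend to zero.

\section{Discussion}\label{sec:disc}

In the critical regime, noise enters the value of the Fantope program through one number, and \eqref{eq:Lambda} computes it. The penalty affects that number only through the two Gaussian integrals $\rho$ and $\chi$. The same formula therefore covers the elementwise penalty, the blockwise penalty and their combinations.

Our results concern Gaussian data, a fixed view size, known noise levels and the program for the leading component. Views of growing size and the deflated programs for later components are not treated. The negative statements concern the matrix $\Hhat$. Below the threshold it places vanishing mass on the signal, but its leading eigenvector might still be correlated with the signal. Deciding this would require a description of the outlying eigenvalues of $\Hhat$, which we do not give.

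\appendix
\section{Appendix: technical proofs}

\subsection{Proofs for Section \ref{sec:null}}\label{app:null}

We begin with the matrices from which $\cH$ is built.

A \emph{network} is a multigraph with a source and a sink, constructed from single edges by two operations. Series composition $\alpha\cdot\nu$ joins the sink of $\alpha$ to the source of $\nu$. Parallel composition $\alpha\parallel\nu$ identifies the two sources and the two sinks. Each end of each edge has a colour in $\{1,\dots,m\}$. We write $e_{ab}$ for the edge with colour $a$ at the source and $b$ at the sink, and $\alpha^\top$ for $\alpha$ with source and sink exchanged. Let $(\alpha,\nu)$ count the isomorphisms from $\alpha$ to $\nu$, acting on vertices and edges, that preserve colours, source and sink.

Every network has exactly one of three types. It is an edge, a \emph{series} network with a unique factorization into at least two non-series networks, or a \emph{parallel} network with a factorization, unique up to order, into at least two non-parallel networks. Every vertex lies on a simple path from source to sink.

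Call the vertices of $\alpha$ \emph{view vertices}, and insert a \emph{sample vertex} in the middle of each edge. This splits the edge into two coloured \emph{links}. A labelling maps the view vertices injectively into $\{1,\dots,I\}$ and the sample vertices injectively into $\{1,\dots,n\}$. A link of colour $a$ between labels $t$ and $k$ stands for $x_{t,ka}$, the entry of $x$ for sample $t$ and feature $a$ of view $k$. If $\alpha$ has $e$ edges and $u$ view vertices besides source and sink, define for $i\ne j$
\[
Z_\alpha(i,j)=I^{-u/2}n^{-e/2}\sum\ \prod_{\text{links}}x_{t,ka}.
\]
The sum is over labellings with source $i$ and sink $j$. Put $Z_\alpha(i,i)=0$ and $N_\alpha=I^{-1/2}Z_\alpha$. For the empty series composition, put $N_\emptyset=\Id$. The products are multilinear, so
\begin{equation}\label{eq:orth}
\E Z_\alpha(1,2)=0,\qquad \E Z_\alpha(1,2)Z_\nu(1,2)\to(\alpha,\nu).
\end{equation}
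Lemma \ref{lem:rules} gives the multiplication rules for these matrices.

\begin{proof}[Proof of Proposition \ref{prop:H}]
\emph{The space.} A \emph{network matrix} is a finite sum $\sum_\alpha C_\alpha\otimes N_\alpha$ with fixed coefficients $C_\alpha\in\R^{m\times m}$, where $\alpha=\emptyset$ is allowed. Its $(i,j)$th block is $\sum_\alpha C_\alpha N_\alpha(i,j)$. Call it equivariant if $M(xD)=D^\top M(x)D$ for all $D\in\mathcal G$.

Averaging $DM(xD)D^\top$ over $\mathcal G$ gives an equivariant network matrix. Indeed, labels are injective, so the signed permutations act independently on the colours at different view vertices. Averaging and symmetrizing preserve the type of each network. They also do not increase the distance to a symmetric equivariant sequence. We may therefore apply them to any approximation constructed below.

Let $\cH$ be the closure of the symmetric equivariant network matrices. Let $\cS$ and $\cP$ be the closures of those involving only series and only parallel networks, respectively. Invariance under signed permutations forces the empty part to be a multiple of $\Id$. It forces the edge part to be a multiple of
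\[
m^{-1/2}\sum_{a,b}E_{ab}\otimes N_{e_{ab}},
\]
where $E_{ab}$ are the matrix units. This matrix agrees with $W$ outside the diagonal blocks, and the two are equal in $\cH$. The inner products and the orthogonal decomposition follow from \eqref{eq:orth}. By Lipschitz continuity, it suffices to prove (a)--(c) for network matrices.

\emph{Entrywise operations.} Let $(z_\alpha)$, indexed by non-parallel networks, be a centered Gaussian family with covariance $(\alpha,\nu)$. Lemma \ref{lem:rules}(a) is the recursion that defines Wick products of this family. Its errors vanish in every $L^r$, by Gaussian hypercontractivity. Hence $Z_{\nu_1\parallel\dots\parallel\nu_k}(1,2)$ is asymptotically the Wick polynomial of $Z_{\nu_1}(1,2),\dots,Z_{\nu_k}(1,2)$. All these variables have mean zero. It follows that the non-parallel $Z_\alpha(1,2)$ converge jointly, with all moments, to $(z_\alpha)$.

For a symmetric equivariant network matrix $M$, the block $\sqrt pM^{12}$ thus converges to a matrix polynomial $Q(z)$. Expand $f(Q(z))$ in Wick products. The constant term is zero, because $f$ is odd and equivariance makes the law of $Q(z)$ symmetric. Truncate the expansion and replace each Wick product by the corresponding $Z_\nu$. This gives network matrices that approximate $f[M]$, so $f[M]\in\cH$.

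If $M\in\R W\oplus\cS$ has norm one, then $Q$ is linear. By equivariance, $Q(z)$ is a standard Gaussian matrix $G$. The first-order term of $f(G)$ is $\rho_fG$, again by equivariance. All higher terms correspond to parallel networks. This proves (b), and a nonlinear $f$ shows that $\cP\ne\{0\}$.

\emph{Spectral operations.} The form $(\cdot,\cdot)$ is multiplicative over series factorizations. The completed span of the networks and $\emptyset$ is therefore the full Fock space over the non-series networks. For non-series $\alpha$, the right side of Lemma \ref{lem:rules}(b) defines a bounded operator $L_\alpha$ on this space, with $L_\alpha\emptyset=\alpha$.

By Lemma \ref{lem:rules}(c), H\"older's inequality and interpolation, the error in that rule vanishes in every normalized Schatten norm of finite order. The rule can thus be iterated. By induction on the number of factors, every $N_\n$ is asymptotically a polynomial in non-series matrices $N_\alpha$.

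It follows that every polynomial in a network matrix $M$ is asymptotically a network matrix. The limits of $p^{-1}\E\tr M^k$ exist and grow at most exponentially, because the $L_\alpha$ are bounded. For symmetric $M$, the expected spectral distribution therefore converges, with all moments, to a compactly supported law. Polynomial approximation gives $\psi(M)\in\cH$.

Now let $Y\in\cP$ be an equivariant network matrix of norm one. For a word $u_1\cdots u_k$ in the letters $W,Y$, let $[u_1\cdots u_k]$ be the network matrix obtained by multiplying coefficients and composing networks in series. The empty word gives $\Id$. Lemma \ref{lem:rules}(b) yields, up to negligible error,
\[
u_0[u_1\cdots u_k]=[u_0u_1\cdots u_k]+\mathbb I(u_0=u_1)[u_2\cdots u_k]
+\sqrt\gamma\,\mathbb I(u_0=u_1=W)[u_1\cdots u_k].
\]
The coefficient of the second term is $\lim\E(u_0u_1)^{11}$. This matrix commutes with signed permutations, so it equals $\la u_0,u_1\ra_*\Id$. The third coefficient comes from summing over the middle colour.

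Thus $W$ and $Y$ act on words as $l_1+l_1^*+\sqrt\gamma\,l_1l_1^*$ and $l_2+l_2^*$, where $l_1,l_2$ are the creation operators on the full Fock space over $\R^2$. In the vacuum state, these two operators are free and have the laws of $\mathsf w$ and $\mathsf s$ \cite[Lectures 7 and 13]{ns}. Words of length at least two involve only series networks. This proves (c) for polynomials, and approximation completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cert} and Theorem \ref{thm:null}]
Let $\cU_n$ be the set of symmetric matrices with zero diagonal blocks and off-diagonal blocks in $p^{-1/2}\cB$. In $\cH$, define
\[
\cU=\{U:\Pi[U]=U\},\qquad \cC=\{X:X_+=X\},\qquad h(X)=\sup_{U\in\cU}\la U,X\ra_*.
\]
These are the elements with a representative in $\cU_n$ and with a positive semidefinite representative, respectively. So $\cU$ is closed, bounded, convex and orthogonal to $\Id$, while $\cC$ is a closed convex cone.

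Write $f_t(B)=\Pi(tB)$. Since $f_t(B)$ maximizes $t\la U,B\ra-\|U\|_2^2/2$ over $\cB$, we have $\omega(B)-C/t\le\la f_t(B),B\ra\le\omega(B)$. Testing with $f_t[X]\in\cU$ gives
\begin{equation}\label{eq:h}
h(X)=\lim_n p^{-3/2}\,\E\,\Omega(X).
\end{equation}
The diagonal blocks do not contribute to this limit, by the Cauchy--Schwarz inequality.

For a unit $Y\in\cP$, let $A_c=c_0\Id+c_1W+c_2Y$ and $X_c=(A_c)_+$. Proposition \ref{prop:H}(c) gives $\|X_c\|_*^2=2F(c)$. The gradient of $\|A_+\|_*^2/2$ is $A_+$, so $F$ is differentiable and
\begin{equation}\label{eq:Xc}
X_c=F_0\Id+F_2Y+X_c',\qquad X_c'\in\R W\oplus\cS,\qquad
\la X_c',W\ra_*=F_1,\qquad \|X_c'\|_*=q.
\end{equation}
Taking $t=0$ in \eqref{eq:Lambda} and using $\|\mathsf w\|\le2+\sqrt\gamma$ shows that $\Lambda\le2+\sqrt\gamma$.

\medskip\noindent
\emph{Step 1: every $X\in\cC$ satisfies}
\begin{equation}\label{eq:step1}
\la W,X\ra_*-h(X)\le\Lambda\la\Id,X\ra_*.
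\end{equation}
Adding a multiple of $\Id$ leaves the left side unchanged. By continuity, we may therefore assume that $X-\epsilon\Id\in\cC$ for some $\epsilon>0$. Write
\[
X=x_0\Id+aM+bY,\qquad a,b\ge0,
\]
with unit vectors $M\in\R W\oplus\cS$ and $Y\in\cP$. By Proposition \ref{prop:H}(b), $f_t[M]$ is $\rho(t)M$ plus an element of $\cP$ of norm $\chi(t)$. Hence
\begin{equation}\label{eq:hlow}
h(X)\ge\rho(t)a-\chi(t)b\qquad\text{for all }t\ge0.
\end{equation}

Consider the function $c\mapsto\la X,A_c\ra_*-F(c)$. It is at most
\[
\|X\|_*\|X_c\|_*-\tfrac12\|X_c\|_*^2-\epsilon\la\Id,(A_c)_-\ra_*.
\]
The quantity $\|X_c\|_*+\la\Id,(A_c)_-\ra_*$ is continuous, homogeneous, and positive for $c\ne0$. The function thus tends to $-\infty$ and attains its maximum. At a maximizer, $X_c$ and $X$ have the same inner products with $\Id$, $W$ and $Y$. Therefore
\[
\|X_c\|_*^2=\la X_c,A_c\ra_*=\la X,A_c\ra_*\le\la X,X_c\ra_*,
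\]
and $\|X_c\|_*\le\|X\|_*$. We obtain $F_0=x_0$, $F_1=\la W,X\ra_*$, $F_2=b$ and $q\le a$. Since $\rho\ge0$, \eqref{eq:hlow} and \eqref{eq:Lambda} give \eqref{eq:step1}.

\medskip\noindent
\emph{Step 2: if $U\in\cU$ and $\ell\,\Id-W+U\in\cC$, then $\ell\ge\Lambda$.}
Write $U=aM+bY'$, with $a,b\ge0$ and unit vectors $M\in\R W\oplus\cS$ and $Y'\in\cP$. The point of $\cU$ nearest to $tM$ is $f_t[M]$, so
\begin{equation}\label{eq:nearest}
a^2+b^2-2ta\ge\rho(t)^2+\chi(t)^2-2t\rho(t).
\end{equation}
In particular, $\liminf_{t\to\infty}\rho(t)\ge a$. As $\rho$ is continuous and $\rho(0)=0$, there are $t_j$ with $\rho(t_j)\le a$ and $\rho(t_j)\to a$. Then \eqref{eq:nearest} gives $\limsup_j\chi(t_j)\le b$.

Fix $c$ with $F_0>0$. In \eqref{eq:Xc}, take $Y=\pm Y'$ with the sign chosen so that $F_2Y=-|F_2|Y'$. Then
\[
0\le\la X_c,\ell\,\Id-W+U\ra_*\le\ell F_0-F_1+qa-|F_2|b.
\]
Hence $\ell F_0\ge\inf_t\{F_1-\rho(t)q+\chi(t)|F_2|\}$, as required.

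\medskip\noindent
\emph{Step 3: duality.} The convex set $\cU+\ell\,\Id-\cC$ is closed, since $\cU$ is weakly compact. If it does not contain $W$, a vector $X\in\cH$ strictly separates $W$ from it. This vector has nonnegative inner product with all of $\cC$, and testing against $X_-$ shows that $X\in\cC$. Thus, for each $\ell$, at least one of the following holds:
\begin{itemize}
\item[(D)] $\ell\,\Id-W+U\in\cC$ for some $U\in\cU$;
\item[(P)] $\la W,X\ra_*-h(X)>\ell\la\Id,X\ra_*$ for some $X\in\cC$.
\end{itemize}
By Step 1, (D) holds for every $\ell>\Lambda$. By Step 2, (P) holds for every $\ell<\Lambda$.

\medskip\noindent
\emph{Step 4: the lower bound.} Let $\ell<\Lambda$ and take a positive semidefinite representative of $X$ in (P). After adding a small multiple of $\Id$, we may assume $\la\Id,X\ra_*>0$. With $V'=\sqrt{n/p}\,V(S_0)$, definition \eqref{eq:primal} gives
\[
V'\tr X\ge\la W,X\ra-p^{-1/2}\Omega(X).
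\]
As a function of $x$, $V'$ has gradient of norm at most $2\|x\|_{op}/\sqrt{np}$. The Gaussian Poincar\'e inequality gives $\operatorname{Var}V'=O(1/n)$. Also $p^{-1}\tr X$ is bounded in $L^2$. Divide the last display by $p$, take expectations and use \eqref{eq:h}. This gives $\liminf\E V'\ge\ell$. Hence $V(S_0)\ge\sqrt\gamma\Lambda-o_p(1)$.

\medskip\noindent
\emph{Step 5: the certificate.} Let $\ell>\Lambda$. Statement (D) allows an error that is small in the Frobenius norm, and we must remove it.

Let $\bar x$ be the Euclidean projection of $x$ onto $\{\|x\|_{op}\le(2+\sqrt\gamma)\sqrt n\}$. Let $\bar W$ and $\bar S_0$ be computed from $\bar x$. They are $L$-regular for some $L$. They agree with $W$ and $S_0$ with high probability, and also in the norm $\|\cdot\|_*$.

For $\mu>0$, define
\[
U_\mu=\arg\min_{U\in\cU_n}\big\{\|(\bar W-U-\ell\,\Id)_+\|_2^2+\mu\|U\|_2^2\big\},
\qquad R=(\bar W-U_\mu-\ell\,\Id)_+.
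\]
Both are equivariant, since the minimizer is unique. Comparison with the matrix in (D) gives $\|R\|_*^2\le C\mu$.

Let $\Delta$ denote the difference between the values at two inputs. The optimality conditions give $\la\Delta R-\mu\Delta U_\mu,\Delta U_\mu\ra\ge0$. The map $A\mapsto A_+$ is a projection onto a convex set, so $\|\Delta R\|_2^2\le\la\Delta R,\Delta\bar W-\Delta U_\mu\ra$. Together these give
\[
\|\Delta R\|_2^2+\mu\|\Delta U_\mu\|_2^2\le\la\Delta R,\Delta\bar W\ra.
\]
Thus $U_\mu$ is regular, and $R$ is $L$-regular with $L$ independent of $\mu$.

Fix $\epsilon>0$, and let $R'$ be $R$ soft-thresholded entrywise at $\epsilon/\sqrt p$. By Lemma \ref{lem:split}, we can choose $\mu$ so that $\|R'\|_{op}\le\epsilon$ with high probability. The regular matrix $\tilde U=U_\mu+R-R'$ has blocks in $(1+C\epsilon)p^{-1/2}\cB$ and satisfies
\[
\bar W-\tilde U\preceq\ell\,\Id+R'.
\]
Put $\pi=(1-\epsilon)/(1+C\epsilon)$ and $U=\pi\sqrt{p/n}\,\tilde U$. Its blocks lie in $(1-\epsilon)n^{-1/2}\cB$. Since $W-\pi\tilde U=\pi(W-\tilde U)+(1-\pi)W$, we have $\lambda_{\max}(S_0-U)\le\sqrt\gamma\,\ell+C\epsilon$ with high probability. As $\ell>\Lambda$ and $\epsilon>0$ were arbitrary, Proposition \ref{prop:cert} follows. With \eqref{eq:dual} and Step 4, this proves the convergence in Theorem \ref{thm:null}.

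\medskip\noindent
\emph{Step 6: positivity.} Let $f(B)=B-\Pi(B)$ and $e=\|f[W]\|_*$. Then $e>0$, since $\cB$ is bounded. By Proposition \ref{prop:H},
\[
f[W]=\rho_fW+(e^2-\rho_f^2)^{1/2}Y
\]
for a unit $Y\in\cP$. Its limiting spectrum lies in $[-K,K]$, where $K=(2+\sqrt\gamma)\rho_f+2e$. The projection property gives $h(f[W])=\la\Pi[W],f[W]\ra_*$. Applying \eqref{eq:step1} to $X=\Id+f[W]/K$ yields
\begin{equation}\label{eq:positive}
\Lambda\ge\frac{e^2}{(2+\sqrt\gamma)\rho_f+2e}>0.\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:quarter}]
Here $\rho_f=\delta_\tau:=\mathbb P(|G|>\tau)$ and $e=e_\tau$. Gaussian tail estimates give $e_\tau^2\sim2\delta_\tau/\tau^2$, so $\delta_\tau=o(e_\tau)$. The lower bound follows from \eqref{eq:positive}.

For the upper bound, take $t=1+\tau^{-3}$. For large $\tau$,
\[
\rho(t)=t(1-\delta_{\tau/t})\ge1+\tfrac12\tau^{-3},\qquad
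\chi(t)\le t\,e_{\tau/t}=\{1+o(1)\}e_\tau.
\]
Scale $c$ so that $F_0=1$. Then $|F_1|\le q$ and $|F_2|\le2$, and the ratio in \eqref{eq:Lambda} is at most $-\tau^{-3}q/2+\chi(t)|F_2|$. This is negative unless $q\le4\tau^3\chi(t)=o(1)$. By \eqref{eq:Xc}, $\Id+F_2Y$ is within distance $q$ of $\cC$. Since $Y$ has a semicircular spectrum on $[-2,2]$, the bound $q=o(1)$ forces $|F_2|\le1/2+o(1)$, uniformly in $c$. The upper bound follows.
\end{proof}

\subsection{Proofs for Section \ref{sec:spiked}}

Call a symmetric matrix \emph{negligible} if it is the sum of a matrix with operator norm $o_p(1)$ and a matrix whose largest entry is $o_p(n^{-1/2})$. If $\|A\|_{op}=O_p(1)$, comparison with $H=e_1e_1^\top$ shows that every maximizer in \eqref{eq:primal} has $\|H\|_{1,1}=O_p(\sqrt n)$. A negligible matrix therefore has inner product $o_p(1)$ with every such maximizer. In particular, two matrices of bounded operator norm that differ by a negligible matrix have the same value $V$, up to $o_p(1)$.

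\begin{proof}[Proof of Theorem \ref{thm:spike}]
Let $Q=(\Id+\Theta)^{1/2}-\Id$. Then $Q=Q_{TT}$, $Q^2\preceq\Theta$, and
\begin{equation}\label{eq:S}
S=S_0+\Theta+QS_0+S_0Q+QS_0Q.
\end{equation}
Lemma \ref{lem:neg}, applied to $\bar S_0$, shows that $S-S_0-\Theta$ is negligible. So it suffices to evaluate $V(S_0+\Theta)$.

Since $\Theta\succeq0$, this value is at least $V(S_0)$. If $V(\Theta)>0$, restricting a maximizer to $T$ and rescaling gives a maximizer supported on $T$. As $\|(S_0)_{TT}\|_{op}=o_p(1)$, the value is then also at least $V(\Theta)-o_p(1)$. Together with Theorem \ref{thm:null}, this gives the lower bound.

For the upper bound, fix $\epsilon>0$ and $\ell=\sqrt\gamma\Lambda+\epsilon$. Take $U$ from Proposition \ref{prop:cert} and put $A=\bar S_0-U$. Let $U^\Theta$ attain \eqref{eq:dual} for $\Theta$, and put $B=\Theta-U^\Theta_{TT}$. Then $B\preceq V(\Theta)_+\Id$. By Assumption \ref{as:2}, $\|B\|_2=O(1)$ and the largest row norm of $B$ tends to zero.

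Let $P$ project onto the eigenvectors of $B$ with eigenvalues above $\epsilon$. Since $P\preceq B^2/\epsilon^2$, the matrix $P$ has the same two properties, and $P=P_{TT}$. By Lemma \ref{lem:neg}, both $U_{TT}$ and $A-(\Id-P)A(\Id-P)$ are negligible.

The matrix $U^*=U-U_{TT}+U^\Theta_{TT}$ is feasible in \eqref{eq:dual}. Up to a negligible matrix, $S_0+\Theta-U^*$ equals
\[
(\Id-P)A(\Id-P)+B\ \preceq\ (\ell+\epsilon)(\Id-P)+V(\Theta)_+P,
\]
where the inequality holds with high probability. Pairing with a maximizer gives $V(S_0+\Theta)\le\max\{\ell+\epsilon,V(\Theta)\}+o_p(1)$. This proves the value formula.

The argument also applies to $S+t\Theta$ for fixed $t>-1$. Using $\Hhat$ as a feasible point, we obtain
\begin{equation}\label{eq:tilt}
t\la\Theta,\Hhat\ra\le\max\{V((1+t)\Theta),\sqrt\gamma\Lambda\}-\max\{V(\Theta),\sqrt\gamma\Lambda\}+o_p(1).
\end{equation}
In case (i), the right side is $o_p(1)$ for small $t>0$. In case (ii), take a small $t<0$ and use $V((1+t)\Theta)\le(1+t)V(\Theta)$, which holds because the penalty is nonnegative.
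\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Let $a=\kappa\{\beta k+(1-\beta)m\}$. Then $n^{-1/2}\Omega(vv^\top)=\tau a_n$ with $a_n\to a$. For $H\succeq0$,
\[
v^\top Hv\le\frac{\|H\|_{1,1}}{gk},\qquad
v^\top Hv\le\frac1g\sum_{k',\ell}\|H^{k'\ell}\|_2.
\]
Thus $n^{-1/2}\Omega(H)\ge\tau a_n\,v^\top Hv$. Testing with $vv^\top$ and $e_1e_1^\top$ now gives $V(\Theta)=(\theta-\tau a)_++o(1)$.

Part (ii) follows from Theorem \ref{thm:spike}(i), since $\Lambda_\tau>0$. For part (i), inequality \eqref{eq:tilt} with a small $t<0$ gives $v^\top\Hhat v\ge1-o_p(1)$. Then use $\|\Hhat-vv^\top\|_2^2\le2(1-v^\top\Hhat v)$.

For part (iii), write $V_\tau$ for the value at $\tau$. Suppose that $v^\top\Hhat v>1-c$ for some $\tau$, with $c\le1/2$. The trace norm of $\Hhat-vv^\top$ is at most $2\sqrt c$. With high probability $\|S\|_{op}\le C$ and $v^\top Sv\le\theta+c$, and then
\begin{equation}\label{eq:alltau}
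V_\tau(S)\le\theta+C\sqrt c-(1-c)a_n\tau.
\end{equation}
Also $V_\tau(S)\ge-C-C\tau n^{-1/2}$. So $\tau\le\tau_0$ for a constant $\tau_0$ that does not depend on $c$.

Let $\tau'$ be the least positive multiple of $c$ with $\tau'\ge\tau$. Only finitely many values of $\tau'$ can occur. By monotonicity and Theorem \ref{thm:spike}, with high probability
\[
V_\tau(S)\ge V_{\tau'}(S)\ge\sqrt\gamma\Lambda_{\tau'}-c\ge\theta^*-a\tau-(a+1)c.
\]
Comparison with \eqref{eq:alltau} gives $\theta^*-\theta\le C\sqrt c$, which is false for small $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
Put $\lambda=\tau/\sqrt n$ and $E=S-\Theta$. By changing signs, assume $v=s^{-1/2}1_T$, where $T$ is the support. Standard Gaussian covariance bounds give
\[
\|E_{TT}\|_{op}=O_p(\sqrt{s/n}),\qquad
\|E\|_{\infty,\infty}+\|Ev\|_\infty=O_p(\sqrt{\log n/n}).
\]

(i) Let $(\hat\mu,\hat v)$ be the leading eigenpair of
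\[
S_{TT}-\lambda1_T1_T^\top=(\theta-\lambda s)vv^\top+E_{TT},
\]
with $\hat v^\top v\ge0$. Then $\hat\mu\to\theta-\tau\kappa$ in probability and $\|\hat v-v\|_2=O_p(\sqrt{s/n})$. It follows that $\|\hat v-v\|_1=O_p(1)$, and hence $\|E\hat v\|_\infty=O_p(\sqrt{\log n/n})$. The eigenvalue equation now gives $\|\hat v-v\|_\infty=o_p(s^{-1/2})$. So $\hat v$ is positive on $T$ with high probability.

Choose $\ell$ with $\sqrt\gamma\Lambda_\tau<\ell<\theta-\tau\kappa$, and take $U$ from Proposition \ref{prop:cert}. Its entries are at most $(1-\epsilon)\lambda$ in absolute value, and $\E U$ is a multiple of $\Id$. Gaussian concentration gives $\|Uv\|_\infty=O_p(\sqrt{\log n/n})$. The same bound then holds for $\|U\hat v\|_\infty$.

Let $z$ equal $(S-U)\hat v$ outside $T$ and zero on $T$. Thus $\|z\|_\infty=O_p(\sqrt{\log n/n})$. Define
\[
U^*=U-U_{TT}+\lambda1_T1_T^\top+z\hat v^\top+\hat vz^\top.
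\]
The entries of $z\hat v^\top$ are $o_p(\lambda)$, so $U^*$ is feasible in \eqref{eq:dual} with high probability. By construction, $(S-U^*)\hat v=\hat\mu\hat v$.

For unit vectors $y\perp\hat v$, we have $|y^\top v|\le\|\hat v-v\|_2=o_p(1)$. In \eqref{eq:S}, $Q$ is a multiple of $vv^\top$. Lemma \ref{lem:neg} gives $\|U_{TT}\|_{op}=o_p(1)$. Therefore, uniformly in such $y$,
\[
y^\top(S-U^*)y=y^\top(S_0-U)y+o_p(1)\le\ell+o_p(1).
\]
So $\hat\mu$ is the simple largest eigenvalue of $S-U^*$ with high probability. Every feasible $H$ has objective at most $\la S-U^*,H\ra\le\hat\mu$. Equality requires $H=\hat v\hat v^\top$, and this matrix attains it.

(ii) Suppose that $uu^\top$ is a maximizer. Then $\|u\|_1^2=O_p(\sqrt n)$. Keeping the largest $j=\lceil n^{3/4}\rceil$ coordinates of $u$ changes it by $O_p(n^{-1/8})$ in Euclidean norm. Uniformly over $j$-sparse vectors $y$ in the unit ball, $|y^\top Ey|=O_p(\sqrt{j\log p/n})=o_p(1)$. Since $\|E\|_{op}=O_p(1)$, we get $u^\top Eu=o_p(1)$. Thus $V(S)\le V(\Theta)+o_p(1)$. This contradicts Theorem \ref{thm:spike}, because $\lim V(\Theta)<\sqrt\gamma\Lambda_\tau$.
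\end{proof}

\subsection{Auxiliary lemmas}

\begin{lemma}[Multiplication rules]\label{lem:rules}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Let $\alpha,\nu_1,\dots,\nu_k$ be non-parallel, and let $\nu=\nu_1\parallel\dots\parallel\nu_k$. At the entry $(1,2)$,
\[
Z_\alpha Z_\nu=Z_{\alpha\parallel\nu}+\sum_{l=1}^k(\alpha,\nu_l)Z_{\nu\setminus\nu_l}+o_{L^2}(1).
\]
Here $\nu\setminus\nu_l$ omits the $l$th factor, and an empty parallel composition has $Z=1$.
\item Let $\alpha$ and $\nu_1$ be non-series, and let $\nu=\nu_1\cdot\nu'$, where $\nu'$ may be empty. Then
\[
N_\alpha N_\nu=N_{\alpha\cdot\nu}+(\alpha^\top,\nu_1)N_{\nu'}+\sqrt{\gamma/m}\,N_{e_{ac}\cdot\nu'}+\mathcal E,
\]
with $I^{-1}\E\|\mathcal E\|_2^2\to0$. The third term is present only if $\alpha=e_{ab}$ and $\nu_1=e_{bc}$ for some colours $a,b,c$.
\item For each $\alpha$ and each integer $r\ge1$, $I^{-1}\E\tr(N_\alpha N_\alpha^\top)^r=O(1)$.
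\end{enumerate}
\end{lemma}

\begin{proof}
In this proof, vertices include sample vertices. Expand a product according to which vertices of the two networks receive the same label, and call these vertices \emph{shared}. For each variable that occurs twice, substitute $x^2=1+(x^2-1)$ and expand. There are finitely many resulting terms.

A vertex whose label is summed over is \emph{erased} in a term if no variable remains at it. Every link at an erased vertex is matched by a link of the same colour in the other network. So an erased vertex and all its neighbours are shared. Summing over an erased view or sample vertex gives a factor $I\{1+o(1)\}$ or $n\{1+o(1)\}$, respectively. By orthogonality, every other summed vertex contributes $O(I^{1/2})$ to the $L^2$ norm.

(a) Suppose that $d$ internal vertices are shared and $\iota$ are erased. After normalization, the term has $L^2$ norm $O(I^{(\iota-d)/2})$. It is negligible unless every shared internal vertex is erased. In that case, the shared vertices form a union of connected components of the interior of each network, that is, of the network with source and sink removed. The interior of a non-parallel network is connected. So either no internal vertex is shared, or $\alpha$ is matched isomorphically to one $\nu_l$. These cases give the stated terms.

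(b) Consider $\sqrt I\,(N_\alpha N_\nu)(i,j)$ for $i\ne j$, and let $k$ be the vertex joining the two networks. Let $d$ count all shared vertices, including $k$, and let $\iota$ count the erased ones. The term has norm $O(I^{(\iota+1-d)/2})$.

Not all shared vertices can be erased. Otherwise, following a path in $\alpha$ from $k$ would show that $i$ is erased, whereas its label is fixed. Thus only terms with exactly one non-erased shared vertex $u$ matter. If $d=1$, we obtain $N_{\alpha\cdot\nu}$.

Suppose that $d>1$. The erased vertices form a union of components of $\alpha$ with $u$ removed, and they do not include $i$. Every vertex lies on a simple path from source to sink, so each component contains $i$ or $k$. Hence the erased vertices form the component of $k$, and $u$ either equals $i$ or separates $k$ from $i$. The same holds in $\nu$ with $j$ in place of $i$. The two pieces between $u$ and $k$ are matched isomorphically.

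Since $\alpha$ is non-series, there are two possibilities.
\begin{itemize}
\item If $u=i$, the matched piece of $\nu$ is a copy of $\alpha^\top$ and must be $\nu_1$. This gives $(\alpha^\top,\nu_1)N_{\nu'}$, when $\nu'$ is nonempty.
\item Otherwise $\alpha=e_{ab}$, the vertex $u$ is its sample vertex, and $\nu_1=e_{bc}$. Summing over $k$ gives $\sqrt{I/n}\,N_{e_{ac}\cdot\nu'}$, and $I/n\to\gamma/m$.
\end{itemize}

For a diagonal entry $(N_\alpha N_\nu)(i,i)$, the same count gives $O(I^{(\iota+1-d)/2})$, now with $i$ shared. Only complete cancellation contributes. The entry is therefore $(\alpha^\top,\nu)+o_{L^2}(1)$. This supplies the second term when $\nu'$ is empty, and completes (b).

(c) We use the counting argument of \cite{amp}. The trace involves $2r$ copies of the network, each with $d$ internal vertices, say. A nonzero expectation requires every variable to occur in at least two copies. Call a vertex \emph{early} if its label occurs in an earlier copy, and \emph{late} if it occurs in a later one. Each link has both ends early or both ends late. So every vertex is at least one of the two.

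In each copy except the first and last, one terminal is early and the other is late. A path between them contains a vertex that is both. Counting each label at its first and last occurrence shows that twice the number of labels is at most $2r(d+2)-(2r-2)$. There are thus $O(I^{r(d+1)+1})$ contributing labellings, which matches the normalization.
\end{proof}

For a regular sequence $M$, the matrices $\E M$ and $\E M^2$ commute with $\mathcal G$ and are therefore multiples of $\Id$. We use this in the next two lemmas.

\begin{lemma}[From the Frobenius norm to the operator norm]\label{lem:split}
Given $L$ and $\epsilon>0$, there is $\delta>0$ with the following property. Let $R$ be $L$-regular with $\|R\|_*<\delta$, and let $R'$ be $R$ soft-thresholded entrywise at $\epsilon/\sqrt p$. Then $\|R'\|_{op}\le\epsilon$ with high probability.
\end{lemma}

\begin{proof}
The matrix $R'$ is also $L$-regular, and $\E\|R'u\|_2^2\le\delta^2$ for $\|u\|_2\le1$ and large $n$. We treat sparse vectors and spread vectors separately.

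Fix $\eta\in(0,1)$. The function $\|R'u\|_2$ is $Ln^{-1/2}$-Lipschitz in $x$. The unit vectors with at most $\lceil\eta p\rceil$ nonzero entries have a $1/2$-net, taken support by support, of size $\exp\{Cp\eta\log(e/\eta)\}$. Gaussian concentration gives, with high probability and for all such vectors,
\[
\|R'u\|_2\le2\delta+CL\sqrt{\eta\log(e/\eta)}.
\]
Choose $\eta$, and then $\delta$, so that this is at most $\epsilon/8$.

Let $\mathcal D=\{u:\|u\|_2\le1,\ \|u\|_\infty^2\le1/(\eta p)\}$. Fix $u\in\mathcal D$ and put $\phi(x)=u^\top R'u$. Then $|\E\phi|\le\delta$. The set $J=\{(i,j):|R_{ij}|\ge\epsilon/\sqrt p\}$ has at most $p\|R\|_2^2/\epsilon^2$ elements, and $R'$ is locally zero outside $J$. Hence, almost everywhere,
\[
\|\nabla\phi\|_2^2\le\frac{L^2}{n}\sum_{(i,j)\in J}u_i^2u_j^2
\le\frac{L^2\|R\|_2^2}{np\,\eta^2\epsilon^2}.
\]

For a Lipschitz function of a standard Gaussian vector, Pisier's inequality \cite{pisier} states that
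\[
\E e^{t(\phi-\E\phi)}\le\E e^{\pi^2t^2\|\nabla\phi\|_2^2/8}.
\]
Take $t=\pm Kp$ with $K=80/\epsilon$. The right side is at most $\E\exp(K'\|R\|_2^2)$, where $K'$ depends only on $L,\epsilon,\eta,\gamma$. The variable $\|R\|_2$ has mean at most $\delta\sqrt p$ and is $Ln^{-1/2}$-Lipschitz. So this expectation is at most $2\exp(2K'\delta^2p)$ for large $n$. If $2K'\delta^2\le1$ and $\delta\le\epsilon/8$, Markov's inequality gives
\[
\mathbb P(|\phi|>\epsilon/4)\le4e^{-9p}.
\]

The set $\mathcal D$ has a $1/4$-net of size at most $9^p$. With high probability, therefore,
\[
\sup_{u\in\mathcal D}|u^\top R'u|\le\epsilon/4+\|R'\|_{op}/2.
\]
Every unit vector is $u'+u''$, where $u'$ consists of its $\lceil\eta p\rceil$ largest coordinates and $u''\in\mathcal D$. Its quadratic form is at most $|u''^\top R'u''|+2\|R'u'\|_2$ in absolute value. Thus $\|R'\|_{op}\le\epsilon/2+\|R'\|_{op}/2$.
\end{proof}

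\begin{lemma}\label{lem:neg}
Let $M$ be regular with $p^{-1}\E\tr M\to0$. Let $T$ be a deterministic set of $o(n)$ coordinates. Let $Q$ be deterministic and symmetric, with $\|Q\|_2=O(1)$ and largest row norm $r_n\to0$. Then $\|M_{TT}\|_{op}=o_p(1)$, and $QM+MQ$ is negligible.
\end{lemma}

\begin{proof}
Since $\|\E M\|_{op}\to0$, we may center $M$. For fixed vectors $u,u'$, the variable $u^\top Mu'$ is then sub-Gaussian with scale $Cn^{-1/2}\|u\|_2\|u'\|_2$. A net argument gives $\|M_{TT}\|_{op}=O_p(\sqrt{|T|/n})$.

Also $\E(QM)_{ij}^4\le C\|Q_{i\cdot}\|_2^4/n^2$. Split $QM$ according to whether its entries exceed $\sqrt{r_n/n}$ in absolute value. The small entries are $o(n^{-1/2})$. The matrix of large entries has expected squared Frobenius norm at most
\[
\frac{n}{r_n}\sum_{i,j}\E(QM)_{ij}^4\le Cr_n\|Q\|_2^2\to0.\qedhere
\]
\end{proof}

\end{document}
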